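\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\one{\mathbf 1}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Logarithmic Fluctuations for Competitive Erosion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Color each site of a cylinder of height and circumference $n$ blue or red. Blue particles from the bottom and red particles from the top take turns to walk at random until they find a site of the other color, which they convert. Ganguly, Levine, Peres and Propp proved that in equilibrium the colors are separated by a horizontal line up to an error $o(n)$, and asked for the order of the error. We show that it is $\log n$, with matching upper and lower bounds, and that the mean square displacement of the interface is asymptotic to $\frac1{2\pi}\log n$. We also prove Propp's prediction of conformal invariance in its original form, with point sources on the boundary of a planar domain, up to an error of $O(\log^2 n)$ lattice spacings.
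\end{abstract}

\tableofcontents

\section{Introduction}

In competitive erosion, each site of a finite connected graph with vertex set $V$ is blue or red. The {\bf blue set} $S_s$ at integer time $s$ has a fixed size $k<|V|$ and is updated using two probability measures $\mu_1,\mu_2$ on $V$. Let $X_s$ be the first site outside $S_s$ visited by a simple random walk started from $\mu_1$, and put $S_s^+=S_s\cup\{X_s\}$. Let $Y_s$ be the first site of $S_s^+$ visited by an independent walk started from $\mu_2$, and put $S_{s+1}=S_s^+\setminus\{Y_s\}$. We call these the blue and red walks. We always take the chain to be stationary, and omit the subscript when $s=0$.

Propp introduced this model in 2003 as a two-sided form of internal diffusion limited aggregation (IDLA). For a planar domain with two point sources on its boundary, he predicted that the colors separate along a conformally invariant curve. Ganguly, Levine, Peres and Propp \cite{GLPP} proved that on a cylinder of size $n$ they separate up to an error $o(n)$. Ganguly and Peres \cite{GP} proved a version of Propp's prediction in which the sources are spread over discs, whose radius tends to zero after the mesh does. Both papers ask for the order of the fluctuations, and \cite[Section 2]{GP} also leaves open the case of point sources. The fluctuations are the subject of a talk by Nicoletti \cite{N}, but we know of no published improvement on $o(n)$. For IDLA itself, logarithmic upper bounds were proved by Jerison, Levine and Sheffield \cite{JLS,JLSc} and by Asselah and Gaudilli\`ere \cite{AG}. Krug and Meakin \cite{KM} predicted logarithmic roughness for fronts of this general kind from a linearized equation.

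Our main result determines the order of the fluctuations in the setting of \cite{GLPP}. The graph is the product of the cycle $\Z_n$ and a path with $n+1$ sites, $\mu_1$ and $\mu_2$ are uniform on the bottom and top rows, and $k=\lfloor\alpha|V|\rfloor$ for a fixed $\alpha\in(0,1)$. Write sites as $z=(x,y)$, and number the rows $y=-n_1,\dots,n_2$, where $n_1=\lfloor k/n\rfloor$. Call a site {\bf misplaced} if it is blue with $y>0$ or red with $y<0$. The {\bf width} $W(S)$ is the largest value of $|y|$ at a misplaced site, or $0$ if there is none.

\begin{theorem}\label{main}
For every $\gamma$ there is $a=a(\alpha,\gamma)$ such that, for all large $n$,
\[ \PP\big(W(S)>a\log n\big)\le n^{-\gamma}. \]
In the other direction, $\PP\big(W(S)\ge\frac1{25}\log n\big)\to1$ as $n\to\infty$.
\end{theorem}

The mean square displacement is smaller, and we can find its leading constant.

\begin{theorem}\label{variance}
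Both $\EE[y(X)^2]$ and $\frac2n\,\EE\sum_{z\ \mathrm{misplaced}}|y(z)|$ equal
\[ \frac1{2\pi}\log n+O(\sqrt{\log n}). \]
\end{theorem}

The proof of Theorem \ref{main} starts from a bound that holds on every graph. It gives a rigorous form of the level set heuristic of \cite{GLPP}. Write $\Delta f(z)=\sum_{z'\sim z}(f(z')-f(z))$.

\begin{theorem}\label{general}
Suppose that all degrees are at most $\kappa$ and all effective resistances are at most $R$. Let $\Delta g=\mu_1-\mu_2$, and let $g_*$ be the $(k+1)$st smallest value of $g$, counted with multiplicity. Suppose that $L,\delta>0$ satisfy:
\begin{itemize}
\item $g<g_*-L$ on the support of $\mu_1$, and $g>g_*+L$ on the support of $\mu_2$;
\item $|g(z)-g(z')|\le\delta$ whenever $z\sim z'$ and the closed interval between $g(z)$ and $g(z')$ meets $[g_*-L,g_*+L]$.
\end{itemize}
Then
\[ \PP\big(\{g\le g_*-L\}\subset S\subset S^+\subset\{g<g_*+L\}\big)\ge1-8|V|\,2^{-L/(15\kappa R\delta)}. \]
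\end{theorem}

This bound also covers Propp's setting. Let $\Omega$ be a bounded simply connected planar domain with analytic boundary, as in \cite{GP}, and let $z_1,z_2$ be distinct boundary points. Let $\psi$ map $\Omega$ conformally onto the strip $\{0<\Im w<1\}$, sending $z_1$ to $-\infty$ and $z_2$ to $+\infty$. Translate $\psi$ so that $\{\Re\psi<0\}$ has a fraction $\alpha$ of the area of $\Omega$.

\begin{theorem}\label{propp}
On the subgraph of $\frac1n\Z^2$ induced by $\Omega$, let $\mu_i$ be the point mass at a site nearest to $z_i$, and let $k=\lfloor\alpha|V|\rfloor$. For every $\gamma$ there is a constant $a$ such that for all large $n$, with probability at least $1-n^{-\gamma}$,
\[ V\cap\Big\{\Re\psi\le-\frac{a\log^2n}n\Big\}\subset S\subset\Big\{\Re\psi\le\frac{a\log^2n}n\Big\}. \]
\end{theorem}

We do not expect the power of the logarithm in Theorem \ref{propp} to be sharp. This and other open questions are discussed in Section \ref{remarks}.

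\section{Logarithmic fluctuations}

Sections \ref{s.cross}--\ref{s.apriori} contain the background: estimates for a walk crossing a band of rows, a lemma that excludes thin blue tentacles, and an a priori bound on the width.

The main idea comes from \cite{JLS}. There, a discrete Poisson kernel is summed over the particles to give a martingale that measures the displacement of the boundary near the pole. An assumed bound on the fluctuations controls the martingale, and the martingale, together with a tentacle lemma, returns a better bound.

In competitive erosion walkers arrive from both sides, so no fixed pole is out of reach of both colors. We let the pole move. Section \ref{s.test} defines a function $\phi_t$ on the cycle that resembles the Poisson kernel with pole at distance $2t$. We extend it harmonically downward for the blue walk and upward for the red walk. The kink at the interface produces a drift. If walkers stopped on average at the mean height of the interface, decreasing $t$ by $1/n$ at each step would cancel this drift. In fact a blue walker can be stopped early by a red site far below the mean height, and a red walker by a blue site far above it. These errors have a definite sign, so we can pay for them by adding a small multiple of the height $y$ to the test function. (The sum of the heights is the Lyapunov function of \cite{GLPP}.)

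The outcome, in Section \ref{s.mart}, is that the smoothed interface lies below a sum of independent variables, up to an error of order $\log n$. Section \ref{s.iterate} uses this to halve the width repeatedly. Section \ref{s.lower} shows that the extremes of the independent sum exceed the error, which gives the lower bound. Section \ref{s.var} proves Theorem \ref{variance}.

We use four facts that hold on any graph. Here $\ip{f,f'}=\sum ff'$.
\begin{enumerate}
\item[(F1)] The \emph{occupation function} $v(z)$ of a stopped walk is its expected number of departures from $z$, divided by $\deg z$. If the walk starts with law $\mu$, it stops with law $\mu+\Delta v$.
\item[(F2)] $X$ and $Y$ have the same law, since $\one_X-\one_Y=\one_{S_1}-\one_{S_0}$ has mean zero.
\item[(F3)] The sets $V\setminus S_s^+$ form a stationary competitive erosion chain with $\mu_1$ and $\mu_2$ exchanged. On the cylinder, its row numbering is given by $-y$.
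\item[(F4)] For $\rho$ with sum zero, put $\|\rho\|_*^2=\ip{\rho,(-\Delta)^{-1}\rho}$. Then $\|\one_z-\one_{z'}\|_*^2$ is the effective resistance $R(z,z')$.
\end{enumerate}

In this section $n$ is large, and all we use about $k$ is that $n_1,n_2\ge cn$, so (F3) lets us exchange the colors. Constants $C,c>0$ depend only on $\alpha$ unless indicated, and numbered constants keep their values. For $x\in\Z_n$, we write $|x|$ for the distance to $0$. A function on $\Z_n$ is evaluated at a site through its column. We write $\partial f$ and $\partial^2f$ for its first difference and centered second difference.

\subsection{Crossing times}\label{s.cross}

Run the walk in continuous time, crossing each edge at rate one, so that its coordinates are independent. The horizontal coordinate has heat kernel $P_u=e^{u\partial^2}\one_0$, which is a nonincreasing function of $|x|$. Let $\sigma_{ij}$ be the time taken to go from row $i$ to row $j$. The horizontal displacement during this crossing has law $p_{ij}=\EE P_{\sigma_{ij}}$.

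\begin{lemma}\label{cross}~
\begin{itemize}
\item[\em(a)] $\|f-p_{ij}*f\|_1\le C|i-j|\,(\|f\|_1\|\partial^2f\|_1)^{1/2}$ for every $f$.
\item[\em(b)] The probability that the walk gets more than $r$ columns from its start during the crossing is at most $C|i-j|/r$.
\item[\em(c)] If $8\le m\le\sqrt n$, $|i|,|j|\le m$ and $j-i\ge m/8$, then $p_{ij}(x)\ge c_K/m$ for $|x|\le Km$.
\end{itemize}
\end{lemma}

\begin{proof}
Reflection at the far end of the cylinder only hastens a crossing, so $\PP(\sigma_{ij}>u)\le C|i-j|/\sqrt u$, as on $\Z$. Integrating gives
\begin{equation}\label{min}
\EE\min(A\sigma_{ij},B)\le C|i-j|\sqrt{AB}\qquad(A,B\ge0).
\end{equation}
Part (a) follows because $\|f-P_u*f\|_1\le\min(u\|\partial^2f\|_1,2\|f\|_1)$. Given $\sigma_{ij}$, Doob's inequality bounds the probability in (b) by $\min(2\sigma_{ij}/r^2,1)$. In (c), we have $\sigma_{ij}\in[m^2,2m^2]$ with probability at least $c$, and $P_u(x)\ge c_K/m$ for $u$ in that interval by the local central limit theorem.
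\end{proof}

\subsection{Excluding thin tentacles}

Think of both walks as continuing forever. Let $Z_j$ be the first site of row $j$ visited by the blue walk. It is uniform on the row and independent of $S$. Let $b_j$ be the expected fraction of row $j$ that lies in $S$.

\begin{lemma}\label{sandwich}
$\PP(y(X)>j)\le b_j\le\PP(y(X)\ge j)$. In particular, $b_j$ is nonincreasing.
\end{lemma}

\begin{proof}
If $y(X)>j$ then $Z_j\in S$, an event of probability $b_j$. The first site of row $j$ visited by the red walk also lies in $S$ with probability $b_j$, and when it does, $y(Y)\ge j$. Now use (F2).
\end{proof}

\begin{definition}
A coloring is {\bf $(m,K)$-porous} if for every $x_0$ there are at least $m^2/K$ red sites with $|x-x_0|\le Km$ and $-m\le y\le m/8$.
\end{definition}

\begin{lemma}\label{tentacle}
For each $K$ there is $\eta>0$ such that, if $m\le\sqrt n$ is a positive multiple of $8$,
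\[ \PP\big(S^+\not\subset\{y\le m/2\}\big)\le n^2\Big((1-\eta)^{m/4}+\eta^{-1}\PP\big(S\text{ is not $(m,K)$-porous}\big)\Big). \]
\end{lemma}

\begin{proof}
Let $q$ be the last probability. Condition on a porous $S$, and let $z=(x_0,j)$ with $m/4\le j<m/2$. Some row $i\in[-m,m/8]$ has at least $m/2K$ red sites within $Km$ columns of $x_0$. Given $Z_j=z$, the site $Z_i$ equals $(x,i)$ with probability $p_{ij}(x_0-x)$. By Lemma \ref{cross}(c), it is red with probability at least some $\eta=\eta(K)>0$.

The event $y(X)>j$ requires both $Z_i$ and $Z_j$ to be blue. Summing over $z\in S$ and using Lemma \ref{sandwich}, we get
\[ b_{j+1}\le\PP(y(X)>j)\le(1-\eta)b_j+q. \]
Hence $b_{m/2}\le(1-\eta)^{m/4}+q/\eta$. The expected number of sites of $S$ with $y\ge m/2$ is at most $n^2b_{m/2}$. If there are none, then $S^+\subset\{y\le m/2\}$.
\end{proof}

\subsection{A priori bound on the width}\label{s.apriori}

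Let $\epsilon(m)=\PP(W(S)>m)+\PP(W(S^+)>m)$. This quantity is unchanged by (F3).

\begin{lemma}\label{apriori}
$\epsilon(m)\le Cn^2e^{-cm/\log n}$ for $1\le m\le\sqrt n$.
\end{lemma}

This is Theorem \ref{general} with $g=y/n$, $g_*=0$, $\delta=1/n$, $L=m/n$, and the standard bound $R\le C\log n$ for an $n$ by $n$ grid. Theorem \ref{general} is proved in Appendix \ref{a.general}, using only (F1)--(F4).

\subsection{The test function $F_t$}\label{s.test}

Fix an integer $8\le m\le\sqrt n$ and let $M=m+2$. Define operators on $\Z_n$ by
\[ \Lambda_1f=f-p_{-M-1,-M}*f,\qquad\Lambda_2f=f-p_{M+1,M}*f,\qquad\Lambda=\Lambda_1+\Lambda_2. \]
Thus $\Lambda_1f$ is the normal derivative of the harmonic extension of $f$ below row $-M$, and $\Lambda_2 f$ is the same above row $M$. For $t>0$ put
\[ \phi_t=e^{-t\Lambda}\one_0,\qquad\lambda_t=\Big(\max_{i=1,2}|\Lambda_i\phi_{9t/10}|\Big)*\phi_{t/10},\qquad F_t(x,y)=\phi_t(x)+y\lambda_t(x). \]
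The function $\lambda_t$ is a smooth majorant:
\begin{equation}\label{major}
\lambda_t\ge|\Lambda_i\phi_t|\qquad(i=1,2).
\end{equation}
We write $\tau=\min(t,n)$ throughout.

\begin{lemma}\label{test}~
\begin{itemize}
\item[\em(a)] $\phi_t$ is a probability vector and a nonincreasing function of $|x|$. It satisfies
\[ \|\phi_t\|_\infty\le C/\tau,\qquad\sum_{|x|>r}\phi_t(x)\le Ct/r,\qquad\|\phi_t-1/n\|_1\le Ce^{-ct/n}. \]
\item[\em(b)] If $\mathcal D$ is a product of $j\le3$ operators chosen from $\partial,\Lambda_1,\Lambda_2$, then $\|\mathcal D\phi_t\|_1\le C\tau^{-j}$ and $\|\mathcal D\lambda_t\|_1\le C\tau^{-j-1}$. Also $\|\lambda_t\|_\infty\le C\tau^{-2}$, and $\|\lambda_{t'}-\lambda_t\|_1\le C(t'-t)\tau^{-2}$ for $t'\ge t$.
\item[\em(c)] If $t\to\infty$ and $t/n\to0$, then $t\phi_t(0)\to\frac1{2\pi}$ and $t\|\lambda_t\|_1\to\frac{10}{9\pi}$.
\end{itemize}
\end{lemma}

\begin{proof}
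For $\theta\in\frac{2\pi}n\Z\cap(-\pi,\pi]$, define $\beta\ge0$ by $\sinh(\beta/2)=|\sin(\theta/2)|$. The function $e^{\mathrm i\theta x}\cosh(\beta(y+n_1+\frac12))$ is harmonic off the top row. So, with $L_i=n_i-M+\frac12\ge cn$, the eigenvalue of $\Lambda_i$ at frequency $\theta$ is
\[ a_i(\theta)=1-\frac{\cosh(\beta(L_i-1))}{\cosh(\beta L_i)}=1-\exp\Big(-\int_{L_i-1}^{L_i}\beta\tanh(\beta u)\,du\Big). \]
This formula shows that $c|\theta|\le a_i(\theta)\le C|\theta|$, that $a_i$ is $C$-Lipschitz, and that $a_i(\theta)/|\theta|\to1$ when $\theta\to0$ and $n|\theta|\to\infty$.

(a) We have $\phi_t=\EE P_\Sigma$, where $\Sigma$ is the sum of a Poisson number, of mean $2t$, of independent one-row crossing times. This gives the first sentence. The tail sum is at most $\EE\min(2\Sigma/r^2,1)$, which is at most $Ct/r$ by subadditivity and \eqref{min}. The other two bounds follow by Fourier inversion from $a_i\ge c|\theta|$.

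(b) Monotonicity gives $\|\partial\phi_t\|_1\le2\phi_t(0)\le C/\tau$. Since $\phi_t=\phi_{t/2}*\phi_{t/2}$, we get $\|\partial^2\phi_t\|_1\le C/\tau^2$. Lemma \ref{cross}(a) then gives $\|\Lambda_i\phi_t\|_1\le C/\tau$. For a product $\mathcal D$, split $\phi_t$ into $j$ equal convolution factors and apply one operator to each. The bounds on $\lambda_t$ follow from its definition, Young's inequality, and $\frac d{dt}\phi_t=-\Lambda\phi_t$.

(c) By dominated convergence in the inversion formula, uniformly for bounded $u=x/t$,
\[ t\phi_t(x)=\frac2{\pi(4+u^2)}+o(1),\qquad t^2\Lambda_i\phi_t(x)=\frac{4-u^2}{\pi(4+u^2)^2}+o(1). \]
The second limit has $L^1$ norm $1/\pi$. To control the tail of $f=\Lambda_i\phi_t$, note that its Fourier transform $a_ie^{-t(a_1+a_2)}$ changes by at most $Cn^{-1}e^{-ct|\theta|}$ between consecutive frequencies. Parseval's identity gives $\sum|x|^2f(x)^2\le C/t$, so $\sum_{|x|>Kt}|f(x)|\le C/(t\sqrt K)$ by Cauchy--Schwarz. Hence $t\,\|\max_i|\Lambda_i\phi_t|\,\|_1\to1/\pi$. Apply this at time $9t/10$.
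\end{proof}

\subsection{The martingale}\label{s.mart}

Put
\[ \rho=\one_S-\one_{\{y<0\}}-\tfrac12\one_{\{y=0\}},\qquad h(x)=\sum_y\rho(x,y). \]
We regard $h(x)$ as the height of the interface in column $x$. Note that $y\rho\ge0$, $|h|\le W(S)+\frac12$ and $|\sum h|\le n/2$. Let $U$ be the column where the blue walk first reaches row $-M$, and $U'$ the column where the red walk first reaches row $M$. They are uniform, and independent of each other and of $S$. We write $\rho_s,h_s,U_s,U'_s$ for these objects at time $s$.

\begin{lemma}\label{step}
Let $t\ge M$, and condition on a set $S$ with $W(S)\le m$. Then
\begin{gather}
n\EE[F_t(X)-F_t(Y)]\le-\ip{\Lambda\phi_t,h}+\|\lambda_t\|_1+CM^2/\tau^2,\label{drift}\\
n\EE|F_t(X)-\phi_t(U)|+n\EE|F_t(Y)-\phi_t(U')|\le C\sqrt{M/\tau}.\label{close}
\end{gather}
\end{lemma}

\begin{proof}
We drop the subscript $t$ and treat the blue walk first, using only that $\{y\le-M\}\subset S\subset\{y<M\}$. Let $v$ be its occupation function up to $X$. By (F1), $nv+y$ is harmonic on $S$ and equals $y$ off $S$. So
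\[ nv(z)=\EE_z[y(X)]-y(z), \]
where the subscript $z$ means that the walk starts at $z$. In particular $0\le nv\le2M$ on $\{y\ge-M\}$. Put $u(x)=nv(x,-M)$.

Given $f,f'$ on $\Z_n$, let $H=f+(y+M)f'$ on $\{y\ge-M\}$, and extend $H$ harmonically below by $H(\cdot,y)=p_{y,-M}*f$. Then $\Delta H=\partial^2H$ for $|y|<M$, and $\Delta H=\partial^2f+f'-\Lambda_1f$ on row $-M$. By (F1),
\begin{equation}\label{green}
n\EE H(X)=\sum f+\ip{f'-\Lambda_1f,u}+O\big(M^2\|\partial^2f\|_1+M^3\|\partial^2f'\|_1\big).
\end{equation}
Take $f=\phi-M\lambda$ and $f'=\lambda$, and let $\chi=\lambda-\Lambda_1\phi$. Lemma \ref{test}(b) gives
\[ n\EE F(X)=\sum\phi-M\|\lambda\|_1+\ip{\chi,u}+O(M^2/\tau^2). \]
To pass row $j$, the walk must enter it at a blue site. Therefore
\[ u(x)=\sum_{j=-M}^{M-1}\PP_{(x,-M)}(y(X)>j)\le\sum_{j=-M}^{M-1}\big(p_{-M,j}*\one_S(\cdot,j)\big)(x). \]
By \eqref{major} we have $\chi\ge0$, so we may multiply this inequality by $\chi$ and sum. Lemmas \ref{cross}(a) and \ref{test}(b) give $\|\chi-p_{-M,j}*\chi\|_1\le CM/\tau^2$. Column $x$ has $h(x)+M+\frac12$ blue sites with $y\ge-M$, and $\sum\chi=\|\lambda\|_1$. Hence
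\begin{equation}\label{blue}
n\EE F(X)\le\sum\phi+\ip{\lambda-\Lambda_1\phi,h}+\tfrac12\|\lambda\|_1+CM^2/\tau^2.
\end{equation}

Now condition on $S^+$, whose height function $h^+$ satisfies $h^+\ge h$. Turn the cylinder over and repeat the argument for $V\setminus S^+$, with $-\phi$ in place of $\phi$. This gives
\[ -n\EE[F(Y)\mid S^+]\le-\sum\phi-\ip{\lambda+\Lambda_2\phi,h^+}+\tfrac12\|\lambda\|_1+CM^2/\tau^2. \]
By \eqref{major} we may replace $h^+$ by $h$. Averaging and adding \eqref{blue} proves \eqref{drift}.

For \eqref{close}, use \eqref{green} with $f'=0$ to get $n\EE\lambda(X)\le C/\tau$ and $n\EE[\phi(X)-\phi(U)]\le CM/\tau$. It remains to bound the positive part of $\phi(U)-\phi(X)$. Let $r=\sqrt{M\tau}$, and let $B$ be the event that the walk gets more than $r$ columns from $U$ between $Z_{-M}$ and $Z_M$. This event is independent of $U$, and
\[ (\phi(U)-\phi(X))_+\le\phi(U)\one_B+\sum_{|x-U|\le r}|\partial\phi(x)|. \]
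By Lemmas \ref{cross}(b) and \ref{test}(b), $n$ times the mean of the right side is at most $CM/r+Cr/\tau\le C\sqrt{M/\tau}$. The same argument applies to the red walk.
\end{proof}

Fix an integer $\ell$ with $M\le\ell\le n$. Let $T=\ell+n\lceil C_0\log m\rceil$, where $C_0$ is chosen using Lemma \ref{test}(a) so that $\|\phi_T-1/n\|_1\le C/m$. We run the chain for $N=n(T-\ell)<n^3$ steps and set $t_s=T-s/n$, so that $t_N=\ell$. Define
\[ \Xi(x)=\sum_{s=0}^{N-1}\big(\phi_{t_{s+1}}(U_s-x)-\phi_{t_{s+1}}(U'_s-x)\big),\qquad\Gamma=\frac1n\sum_{s=1}^N\|\lambda_{t_s}\|_1. \]
The terms of $\Xi(x)$ are independent, symmetric and bounded by $1$. The term with parameter $t$ is also bounded by $C/\tau$, and has variance at most $C/(n\tau)$. Hence
\begin{equation}\label{sizes}
\EE e^{\Xi(x)}\le n^C,\qquad\Gamma\le C\log n.
\end{equation}
Let $\mathcal A$ be the event that $W(S_s)\le m$ for all $0\le s\le N$.

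\begin{lemma}\label{mart}
There is a constant $C_1$ such that for every $x$ and every $0\le r\le\ell$,
\[ \PP\Big(\mathcal A\cap\big\{\phi_\ell*h_N(x)>\Xi(x)+\Gamma+C_1(m^2/\ell+\log m)+r\big\}\Big)\le e^{-cr^2}. \]
\end{lemma}

\begin{proof}
By rotation we may take $x=0$. Let $Q_s=\ip{F_{t_s},\rho_s}$. With $t=t_{s+1}$,
\[ Q_{s+1}-Q_s=F_t(X_s)-F_t(Y_s)+\ip{F_t-F_{t+1/n},\rho_s}. \]
When $W(S_s)\le m$, Taylor's formula and Lemma \ref{test}(b) bound the last term by
\[ \tfrac1n\ip{\Lambda\phi_t,h_s}+CM^2/(n\tau^2). \]
The main term here cancels the one in \eqref{drift}. Put
\[ \xi_s=\big(F_t(X_s)-\phi_t(U_s)-F_t(Y_s)+\phi_t(U'_s)\big)\one_{\{W(S_s)\le m\}}, \]
and let $\mathcal M_j=\sum_{s<j}(\xi_s-\EE[\xi_s\mid S_s])$. This is a martingale. Since $\phi_t(U_s)-\phi_t(U'_s)$ has conditional mean zero, summing over $s$ gives, on $\mathcal A$,
\[ Q_N\le Q_0+\Xi(0)+\mathcal M_N+\Gamma+CM^2\Big(\frac1\ell+\frac{\log m}n\Big). \]
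Here $Q_N\ge\ip{\phi_\ell,h_N}$ because $y\rho_N\ge0$. Also $M^2\le Cn$, and on $\mathcal A$
\[ Q_0\le\tfrac12+M\|\phi_T-1/n\|_1+CM^2\|\lambda_T\|_1\le C. \]

It remains to bound $\mathcal M_N$. We have $|\xi_s|\le C/\tau\le C/\ell$. By \eqref{close}, the conditional variance of $\xi_s$ is at most $C\sqrt M/(n\tau^{3/2})$, and these bounds sum to at most $C$. Freedman's inequality \cite{F} says that a martingale started at zero, with increments bounded by $b$ and total conditional variance at most $w$, exceeds $r$ with probability at most $\exp(-r^2/(2w+2br))$. This gives the lemma.
\end{proof}

\subsection{Narrow interfaces imply narrower interfaces}\label{s.iterate}

\begin{lemma}\label{halve}
There are constants $C_2,c_2$ such that, if $m$ is a power of $2$ with $C_2\log n\le m\le\sqrt n$, then
\[ \epsilon(m/2)\le n^{C_2}\big(\epsilon(m)+e^{-c_2m}\big). \]
\end{lemma}

\begin{proof}
Apply Lemma \ref{mart} with $r=m/64$ and $\ell=\lceil64C_1+2\rceil m$, so that $C_1m^2/\ell\le m/64$. If $C_2$ is large, \eqref{sizes} gives $\Gamma+C_1\log m\le m/64$. It also gives $\PP(\Xi(x)>m/64)\le n^Ce^{-m/64}$. Since $\PP(\mathcal A^c)\le n^3\epsilon(m)$, outside an event of probability $n^C(\epsilon(m)+e^{-cm})$ we have
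\[ W(S_N)\le m\qquad\text{and}\qquad\phi_\ell*h_N\le m/16\ \text{ everywhere}. \]

We claim that $S_N$ is then $(m,K)$-porous for a constant $K$. Let $f(x)\le2m$ count the red sites of column $x$ with $-m\le y\le m/8$. Then $h_N\ge m/8-f$, so $\phi_\ell*f(x_0)\ge m/16$ for every $x_0$. By Lemma \ref{test}(a), the columns farther than $Km$ from $x_0$ contribute at most $m/32$ if $K$ is large. Since $\phi_\ell\le C/m$, the sum of $f$ over the remaining columns is at least $cm^2$. Increasing $K$ proves the claim.

By stationarity and Lemma \ref{tentacle}, $S^+\subset\{y\le m/2\}$ except with probability $n^C(\epsilon(m)+e^{-cm})$. By (F3), the same holds for $V\setminus S\subset\{y\ge-m/2\}$. These two inclusions make both $W(S)$ and $W(S^+)$ at most $m/2$.
\end{proof}

The upper bound in Theorem \ref{main} follows by iteration. Let $m_0$ be the largest power of $2$ not exceeding $a\log n$, where $a\ge2C_2$. Choose $J$ so that $\sqrt n/2<2^Jm_0\le\sqrt n$. Lemmas \ref{halve} and \ref{apriori} give
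\[ \epsilon(m_0)\le\sum_{j=1}^Jn^{C_2j}e^{-c_22^jm_0}+Cn^{C_2J+2}e^{-c\sqrt n/\log n}. \]
Since $J\le\log_2n$, the last term decays faster than any power of $n$. The sum is at most $\sum_{j\ge1}n^{(C_2-c_2a)j}$, which is less than $\frac12n^{-\gamma}$ for large $a$. This proves the upper bound.

\subsection{The lower bound}\label{s.lower}

For the rest of the section take $m=\lceil a(\alpha,4)\log n\rceil$ and $\ell=\lceil\log^3n\rceil$. By the upper bound, $\PP(\mathcal A)\to1$. The next lemma is the usual second moment argument for multiplicative chaos \cite{K}.

\begin{lemma}\label{chaos}
If $b<1/\sqrt{2\pi}$, then $\PP(\min_x\Xi(x)\le-b\log n)\to1$.
\end{lemma}

\begin{proof}
The field $\Xi$ is symmetric, so we may consider its maximum. Let $n'=n/\log n$, and let $\Xi'$ be the sum of the terms with parameter $t\le n'$. The other terms are bounded by $C/n'$ and have total variance $O(\log\log n)$. Freedman's inequality and a union bound give $\max_x|\Xi(x)-\Xi'(x)|\le(\log n)^{2/3}$ with probability tending to one.

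The field $\Xi'$ is rotation invariant, with covariance
\[ \mathcal C(x)=\EE[\Xi'(0)\Xi'(x)]=\frac2n\sum_{s:\,t_s\le n'}\big(\phi_{2t_s}(x)-1/n\big). \]
Lemma \ref{test}(c) gives $\phi_{2t}(x)\le\phi_{2t}(0)=(1+o(1))/(4\pi t)$ uniformly for $\ell\le t\le n'$. Lemma \ref{test}(a) gives $\phi_{2t}(x)\le Ct/|x|^2$. Using the first bound for $t>|x|$ and the second for $t\le|x|$, we find that $\mathcal C(0)=(\frac1{2\pi}+o(1))\log n$ and
\[ \mathcal C(x)\le\Big(\frac1{2\pi}+o(1)\Big)\log_+\frac{n'}{|x|}+C\min\Big(1,\frac{n'}{|x|}\Big)^2\qquad(x\ne0). \]
The third absolute moments of the terms of $\Xi'(x)$ sum to $O(1/\ell)$. So any combination $G=u\,\Xi'(x)+u'\,\Xi'(x')$ with bounded coefficients satisfies $\log\EE e^G=\frac12\EE G^2+o(1)$, uniformly in $x,x'$.

Fix $0<u<\sqrt{2\pi}$ and let
\[ I=\frac1n\sum_x\exp\big(u\,\Xi'(x)-u^2\mathcal C(0)/2\big). \]
Then $\EE I\to1$ and $\EE I^2=(1+o(1))\frac1n\sum_xe^{u^2\mathcal C(x)}$. Since $u^2/2\pi<1$, the terms with $|x|\le n/\sqrt{\log n}$ contribute $o(1)$ to this average. The others have $\mathcal C(x)\le C/\log n$. Hence $I\to1$ in $L^2$.

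For fixed $\varepsilon>0$, the part of $I$ coming from those $x$ with $\Xi'(x)\le(u-\varepsilon)\mathcal C(0)$ has mean at most
\[ e^{\varepsilon(u-\varepsilon)\mathcal C(0)-u^2\mathcal C(0)/2}\,\EE e^{(u-\varepsilon)\Xi'(0)}=e^{-\varepsilon^2\mathcal C(0)/2+o(1)}\to0. \]
So $\max\Xi'>(u-\varepsilon)\mathcal C(0)$ with probability tending to one. Take $u-\varepsilon$ close to $\sqrt{2\pi}$.
\end{proof}

By Lemma \ref{test}(c) for $t\le n/\log n$, and Lemma \ref{test}(b) for larger $t$, we have $\Gamma=(\frac{10}{9\pi}+o(1))\log n$. Apply Lemma \ref{mart} with $r=(\log n)^{2/3}$ and a union bound over $x$. With probability tending to one,
\[ -W(S_N)-\tfrac12\le\min_x\phi_\ell*h_N(x)\le\min_x\Xi(x)+\Big(\frac{10}{9\pi}+o(1)\Big)\log n. \]
Since $\frac1{\sqrt{2\pi}}-\frac{10}{9\pi}>0.045>\frac1{25}$, Lemma \ref{chaos} completes the proof of Theorem \ref{main}.

\subsection{The mean square displacement}\label{s.var}

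Let $\omega$ equal $1$ below row $0$, equal $0$ above it, and equal $q=k/n-n_1$ on it, so that $\sum\omega=k$. Let $-\Delta f=\one_S-\omega$. The mean of $\|\one_{S_s}-\omega\|_*^2$ does not depend on $s$, so (F4) gives
\[ 2\EE[f(X)-f(Y)]+\EE R(X,Y)=0. \]
Let $v_1,v_2$ be the occupation functions of the two stopped walks, given $S$. Since $\Delta(y/n)=\mu_1-\mu_2$, (F1) gives
\[ \EE[f(X)-f(Y)\mid S]=-\ip{\one_S-\omega,\ y/n+v_1-v_2}. \]
Now $v_1$ vanishes off $S$ and $v_2$ vanishes on $S$. We obtain
\begin{equation}\label{balance}
\frac1n\EE\sum_{z\ \mathrm{misplaced}}|y(z)|+\ip{1-\omega,\EE v_1}+\ip{\omega,\EE v_2}=\frac12\EE R(X,Y).
\end{equation}

Write $J=y(X)$. By Lemma \ref{sandwich}, the first term lies between $\sum_{j\ge1}j\PP(|J|>j)$ and $\sum_{j\ge1}j\PP(|J|\ge j)$. So it equals $\frac12\EE J^2+O(\EE|J|)$.

The function $\frac12y_+(y_++1)-qy_+$ has Laplacian $1-\omega$, except on the top row, where the Laplacian is $O(n)$. We have $v_1\le\max R(z,z')\le C\log n$, and $v_1$ vanishes on the top row unless $W(S)>m$, an event of probability at most $n^{-4}$. By (F1), the second term of \eqref{balance} is therefore $\frac12\EE J_+^2+O(\EE|J|)+o(1)$. In the same way, using (F2), the third is $\frac12\EE J_-^2+O(\EE|J|)+o(1)$.

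For the right side, we use that sites with $|y|\le M$ satisfy
\begin{equation}\label{resist}
R(z,z')=\tfrac1\pi\log(1+|z-z'|)+O(1).
\end{equation}
Indeed, the potential kernel $\mathfrak a$ of $\Z^2$, normalized by $\Delta\mathfrak a=\one_0$, equals $\frac1{2\pi}\log|z|+\text{const}+O(|z|^{-2})$; see \cite[Section 4.4]{LL}. Cut off $\frac1{2\pi}\log n-\mathfrak a(\cdot-z)$ smoothly at distance $cn$ from $z$. The result $G_z$ satisfies $-\Delta G_z=\one_z-e_z$ with $e_z=O(n^{-2})$. Then
\[ R(z,z')=\ip{G_z-G_{z'},\ \one_z-\one_{z'}+e_z-e_{z'}}+\|e_z-e_{z'}\|_*^2. \]
The terms involving $e$ are $O(1)$, since $\|G_z\|_1\le Cn^2$ and the spectral gap is at least $c/n^2$. This gives \eqref{resist}.

The column $U'$ is uniform and independent of $X$. By Lemma \ref{cross}(b), $Y$ is within $n/\log n$ columns of $U'$ except with probability $O(n^{-1}\log^2n)$. So $|X-Y|\ge n/\log n$ except with probability $O(1/\log n)$, and $\EE R(X,Y)=\frac1\pi\log n+O(\log\log n)$. Thus \eqref{balance} reads
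\[ \EE J^2+O(\EE|J|)=\frac1{2\pi}\log n+O(\log\log n). \]
Since $\EE|J|\le(\EE J^2)^{1/2}$, Theorem \ref{variance} follows.

\section{Concluding Remarks}\label{remarks}

We end with three questions that the arguments above leave open.

\subsection*{The leading constant}
The variance of $\Xi$ agrees with Theorem \ref{variance} to leading order. This suggests that the loss $\Gamma$ comes only from our one-sided treatment of the drift. We expect $h$ to converge to a logarithmically correlated Gaussian field, and $W(S)/\log n$ to converge to $1/\sqrt\pi$.

\subsection*{Curved interfaces}
Theorem \ref{propp} uses only the a priori bound, which loses a factor $R\asymp\log n$. We expect the true error to be of order $\log n$ lattice spacings. A proof along our lines would need a version of $\phi_t$ for a curved interface that meets the boundary of the domain.

\subsection*{Higher dimensions}
On $\Z_n^{d-1}\times\{0,\dots,n\}$ with $d\ge3$, effective resistances are bounded. Theorem \ref{general} therefore gives width $O(\log n)$ with probability at least $1-n^{-\gamma}$. By analogy with the bound for IDLA in \cite{AG}, the right order should be $\sqrt{\log n}$.

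\appendix
\section{Appendix: Proof of Theorems \ref{general} and \ref{propp}}

\subsection{The interface on a general graph}\label{a.general}

Let $\mathcal N(s)=\EE\,\#\{z\in S:g(z)\ge s\}$. We prove an inequality between neighboring levels and iterate it, in the manner of De Giorgi. Our choice of norm is motivated by the classical fact that the Stefan problem is a contraction in $H^{-1}$; see \cite{B}. The projection $\omega$ below is a form of the divisible sandpile of \cite{LP}.

\begin{lemma}\label{levels}
Under the hypotheses of Theorem \ref{general}, for $g_*+\delta\le b\le g_*+L$,
\[ \int_b^\infty\mathcal N(s)\,ds\le7\kappa R\delta\,\mathcal N(b-\delta). \]
\end{lemma}

\begin{proof}
Let $D=\{g<b\}$, so that $|D|\ge k+1$. Let $B$ be the set of sites of $D$ with a neighbor outside $D$. Then $g\ge b-\delta$ on $B$, and $g$ changes by at most $\delta$ along each edge that touches $B$. The blue walk starts in $D\setminus B$, and the red walk starts outside $D$.

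\emph{The projection.} Define
\[ \Phi(S)=\min\Big\{\|\one_S-\omega\|_*^2:\ \omega\le\one_D,\ \sum\omega=k\Big\}, \]
where $\omega$ may take negative values. Let $\omega$ be the minimizer, and let $\Delta f=\omega-\one_S$ with $\min f=0$. If $\omega(z)<\one_D(z)$, we can move a little mass to $z$ from any other site, so minimality forces $f(z)=0$. Then $\Delta f(z)\ge0$, that is, $\omega(z)\ge\one_S(z)$. Consequently
\begin{equation}\label{kkt}
\one_{S\cap D}\le\omega\le\one_D,\qquad f=0\ \text{ wherever }\ \omega<\one_D.
\end{equation}

\emph{Hitting $B$.} Let $Z,Z'$ be the first sites of $B$ visited by the blue and red walks, continued if necessary. They are independent of $S$. Let $w,w'$ be the occupation functions up to these times. The function $w+g$ is harmonic on $D\setminus B$, and $w'-g$ is harmonic off $D$. The maximum principle gives $w\le b-g$ on $D$, and $w'\le g-b+\delta$ off $D$. By (F1), each of $Z,Z'$ takes any given value with probability at most $2\kappa\delta$. By \eqref{kkt}, $\sum_B\omega\le|S\cap B|+|S\setminus D|$. Hence
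\begin{equation}\label{hit}
\EE\omega(Z),\ \EE\omega(Z')\le2\kappa\delta\,\mathcal N(b-\delta).
\end{equation}

We will bound $\Phi(S_1)$ using the competitor $\omega+\nu-\nu'$, where $\nu\le\one_D-\omega$ and $\nu'$ are probability measures. Such a $\nu$ exists because $|D|\ge k+1$, and $\ip{f,\nu}=0$ by \eqref{kkt}. So
\begin{equation}\label{expand}
\Phi(S_1)-\Phi(S)\le2f(X)-2\ip{f,\one_Y-\nu'}+\|(\one_X-\nu)-(\one_Y-\nu')\|_*^2.
\end{equation}
By (F4) and convexity, the difference of two probability measures has squared norm at most $R$.

\emph{The choice of $\nu'$.} Let $\widetilde Y$ be the first site of $S^+\cup\{f=0\}$ visited by the red walk, and let $\mathcal B=\{f(\widetilde Y)>0\}$. On $\mathcal B$ we have $\widetilde Y=Y$, and we let $\nu'$ be the point mass at a zero of $f$. Off $\mathcal B$, let $\nu'=\one_Y$. In both cases $\ip{f,\one_Y-\nu'}=f(\widetilde Y)$. The last term of \eqref{expand} is at most $\|\one_X-\nu\|_*^2+3R\one_{\mathcal B}$.

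If $\mathcal B$ occurs and $Y\in D$, then $f(Z')>0$, so $\omega(Z')=1$. If $X\notin D$, then $Z\in S$, so $\omega(Z)=1$. By (F2),
\begin{equation}\label{redcost}
\PP(\mathcal B)\le\EE\omega(Z')+\PP(Y\notin D)\le\EE\omega(Z')+\EE\omega(Z).
\end{equation}

Let $v_1,v_2$ be the occupation functions, given $S$, of the walks stopped at $X$ and $\widetilde Y$. Then $v_1$ vanishes off $S$ and $v_2$ vanishes on $S$. The function $\Delta f$ equals $-1$ on $S\setminus D$, equals $\omega\ge0$ on $D\setminus S$, and vanishes elsewhere. By (F1),
\begin{equation}\label{first}
\EE[f(X)-f(\widetilde Y)\mid S]=\ip{\Delta f,\ g-b+v_1-v_2}\le-\sum_{S\setminus D}(g-b)-\sum_{D\setminus S}(b-g)\omega.
\end{equation}

\emph{The choice of $\nu$.} Let $\mathcal G$ be the event that the blue walk reaches $X$ no later than it reaches $B$. Off $\mathcal G$ we have $\omega(Z)=1$, and we take any admissible $\nu$.

Suppose that $\mathcal G$ occurs with $X=z$, so $z\in D\setminus S$. Give a walk started at $z$ a unit load, and run it up to and including its first visit to $B$. At its first visit to each site $z'$, it unloads as much as it can, up to $1-\omega(z')$. Let $\nu_0\le\one_D-\omega$ be the expected mass unloaded at each site. Let $\nu_1$ be the expected load left at the end, viewed as a measure on $B$. Its total mass $q$ is at most $\EE_z\omega(Z)$. Choose $\nu_2\ge0$ of mass $q$ so that $\nu=\nu_0+\nu_2\le\one_D-\omega$.

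Let $u(z')$ be the expected total load carried out of $z'$, divided by $\deg z'$. Then $\one_z+\Delta u=\nu_0+\nu_1$, with $u\ge0$ and $u=0$ on $B$. Therefore
\[ \|\one_z-\nu\|_*^2=\ip{u,\one_z-\nu_0-\nu_1}+2\ip{u,\nu_1-\nu_2}+\|\nu_1-\nu_2\|_*^2\le u(z)+qR. \]
After the first unloading the load is $\omega(z)$. So $u(z)\le\omega(z)G(z)$, where $G(z)$ is the occupation function at $z$ of a walk from $z$ stopped on $B$. The strong Markov property gives $\PP(\mathcal G,X=z\mid S)\,G(z)\le w(z)\le b-g(z)$, and also $\EE[q\one_{\mathcal G}\mid S]\le\EE[\omega(Z)\one_{\mathcal G}\mid S]$. Hence
\begin{equation}\label{bluecost}
\EE\big[\|\one_X-\nu\|_*^2\mid S\big]\le\sum_{D\setminus S}(b-g)\omega+R\,\EE[\omega(Z)\mid S].
\end{equation}

The left side of \eqref{expand} has mean zero. The sum in \eqref{bluecost} is absorbed by the last sum in \eqref{first}. Using \eqref{redcost} and \eqref{hit}, we conclude that
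\[ 2\EE\sum_{S\setminus D}(g-b)\le4R\,\EE\omega(Z)+3R\,\EE\omega(Z')\le14\kappa R\delta\,\mathcal N(b-\delta). \]
The left side is $2\int_b^\infty\mathcal N(s)\,ds$.
\end{proof}

To prove Theorem \ref{general}, put $l=15\kappa R\delta$. We may assume that $L\ge3l$. The function $\mathcal N$ is nonincreasing, and $\kappa R\ge1$. So Lemma \ref{levels} with $b=s+\delta$ gives $\mathcal N(s+l)\le\frac12\mathcal N(s)$ for $g_*\le s\le g_*+L-\delta$. Applying this $\lfloor L/l\rfloor-1$ times, we get
\[ \mathcal N(g_*+L-\delta)\le4|V|\,2^{-L/l}. \]
The site $X$ is adjacent to $S$ or lies in the support of $\mu_1$. Thus $S\subset\{g<g_*+L-\delta\}$ implies $S^+\subset\{g<g_*+L\}$. The other inclusion follows from (F3), which replaces $g$ by $-g$ and $g_*$ by $-g_*$. \qed

\subsection{Point sources in a planar domain}

Rescale so that $V=\Z^2\cap n\Omega$, and put $\psi_n(z)=\psi(z/n)$. Constants may now depend on $\Omega,z_1,z_2$ and $\alpha$. Let
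\[ d(z)=1+\mathrm{dist}(z,n\,\partial\Omega),\qquad r(z)=1+\mathrm{dist}(z,\{nz_1,nz_2\}). \]
A Riemann map of $\Omega$ extends analytically across the boundary. So $\psi_n$ extends a distance $cr$ across the two boundary arcs wherever $r\ge C$, and its $j$th derivative is $O(r^{-j})$ there and inside.

The domain has interior and exterior tangent discs of a fixed radius. From a site of $V$ near the boundary, a lattice ray within $45^\circ$ of the inward normal stays in $V$ and leaves the boundary at linear speed for $cn$ steps. The corresponding statement holds for outward rays from lattice points outside $V$. In particular, the graph is connected for large $n$. Each site is a bounded number of steps from the apex of a cone in $n\Omega$ with fixed aperture and length $cn$. A unit flow spread over this cone has energy $O(\log n)$, and two such flows can be joined through the interior with energy $O(1)$. Hence $R\le C\log n$.

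\begin{lemma}\label{potential}
Normalize $g$ to equal $\Re\psi_n$ at a site with $d\ge cn$. For each $\varepsilon>0$, on the set $\{r\ge\varepsilon n\}$, the increments of $g$ along edges are at most $C_\varepsilon/n$, and $|g-\Re\psi_n|\le C_\varepsilon n^{-1}\log^2n$.
\end{lemma}

\begin{proof}
We pass to the harmonic conjugate, which solves a Dirichlet problem. The gradient of $g$ is a unit flow from the blue source to the red one, of size at most $1$ on each edge. Extend it by zero to $\Z^2$. Fix a smooth simple arc outside $\Omega$ from $z_2$ to $z_1$, normal to the boundary at both ends. Return the unit of flow along a lattice path within bounded distance of the rescaled arc. The resulting flow has no divergence. So there is a function $g^*$ on the faces of $\Z^2$ whose increment from the right of each directed edge to its left is the flow along that edge. We identify faces with their centers.

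Outside $n\Omega$ and away from the return path, $g^*$ is locally constant. After adding a constant, it equals $0$ beside the arc where $\Im\psi=0$, and $1$ beside the other arc. Choose a large constant $C_3$. The outward rays show that $g^*$ takes these same values on all faces with $r\ge C_3$ that have corners both in and out of $V$. Let $\mathcal F$ be the set of faces with $r\ge C_3$ and all four corners in $V$. Then $g^*$ is harmonic on $\mathcal F$ and bounded on its boundary, hence bounded on $\mathcal F$. The difference $e=g^*-\Im\psi_n$ satisfies
\[ |e|\le C/r\ \text{ on }\partial\mathcal F,\qquad|\Delta e|\le C/r^4\ \text{ on }\mathcal F, \]
where $\partial\mathcal F$ denotes the other faces with a corner in $V$ and $r\ge C_3-1$.

A walk on faces started at $w$ travels distance $\varepsilon n/4$ before leaving $\mathcal F$ with probability at most $C_\varepsilon d(w)/n$. This follows from optional stopping for the potential kernel centered in an exterior tangent disc. So, where $r\ge\varepsilon n$, the function $g^*$ is within $C_\varepsilon d/n$ of its value on the nearest arc. We now use the standard difference estimate (see \cite[Section 6.3]{LL}): if $|f|\le A$ and $|\Delta f|\le A'$ on a lattice disc of radius $\varrho$, then the increments of $f$ at the center are at most $C(A/\varrho+A'\varrho)$. Since $\varepsilon$ is arbitrary, this proves the first assertion.

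Let $G$ be the Green function of $\mathcal F$. It is symmetric, it is at most $C_\varepsilon$ at distances above $\varepsilon n/8$, and $\sum_{w'}G(w,w')\le Cn^2$. Suppose that $r(w)\ge\varepsilon n$ and $r(w')\le\varepsilon n/2$. The escape estimate from $w'$ gives
\[ G(w,w')\le C_\varepsilon d(w')/n\le C_\varepsilon r(w')/n. \]
In particular, the walk from $w$ exits at any given face with $r\le\varepsilon n/3$ with probability at most $C_\varepsilon/n$. Green's formula yields
\[ |e(w)|\le\frac{C_\varepsilon}n\Big(1+\sum_{\partial\mathcal F}r^{-1}+\sum_{\mathcal F}r^{-3}\Big)\le\frac{C_\varepsilon\log n}n. \]
By the difference estimate, the increments of $e$ on $\{r\ge\varepsilon n\}$ are at most $C_\varepsilon\log n/(nd)$. By the Cauchy--Riemann equations, the increment of $g-\Re\psi_n$ along an edge equals the increment of $e$ across it, up to $O_\varepsilon(n^{-3})$. Starting with an inward ray, we can join any site with $r\ge\varepsilon n$ to the normalizing site by a path on which $r\ge c_\varepsilon n$ and $\sum1/d\le C_\varepsilon\log n$. Summing along this path proves the second assertion.
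\end{proof}

Choose $\varepsilon$ so small that $\Re\psi<-3$ within $2\varepsilon$ of $z_1$, and $\Re\psi>3$ within $2\varepsilon$ of $z_2$. Near $nz_1$ the function $g$ is subharmonic. Lemma \ref{potential} and the maximum principle give $g<-2$ on the part of $\{r\le\varepsilon n+1\}$ around $nz_1$. Likewise $g>2$ on the part around $nz_2$.

For $|s|\le1$, the number of sites with $\Re\psi_n<s$ is $n^2\,\mathrm{area}\{\Re\psi<s\}+O(n)$, and this area has derivative at least $c$ in $s$. Since $k=n^2\,\mathrm{area}\{\Re\psi<0\}+O(n)$, Lemma \ref{potential} gives $|g_*|\le Cn^{-1}\log^2n$. Thus, for any fixed $a'$ and all large $n$, Theorem \ref{general} applies with
\[ \kappa=4,\qquad R=C\log n,\qquad\delta=C/n,\qquad L=a'n^{-1}\log^2n. \]
The exceptional probability is at most $Cn^{2-ca'}$. Taking $a'$ large and using Lemma \ref{potential} once more proves Theorem \ref{propp}. \qed

\begin{thebibliography}{99}
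\bibitem{AG} A. Asselah and A. Gaudilli\`ere, Sublogarithmic fluctuations for internal DLA, \emph{Ann. Probab.} 41 (2013). arXiv:1011.4592.
\bibitem{B} H. Brezis, Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations, in \emph{Contributions to Nonlinear Functional Analysis}, Academic Press, 1971.
\bibitem{F} D. A. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975), 100--118.
\bibitem{GLPP} S. Ganguly, L. Levine, Y. Peres and J. Propp, Formation of an interface by competitive erosion, \emph{Probab. Theory Related Fields} 168 (2017). arXiv:1501.03584.
\bibitem{GP} S. Ganguly and Y. Peres, Competitive erosion is conformally invariant, \emph{Comm. Math. Phys.} 362 (2018). arXiv:1503.06989.
\bibitem{JLS} D. Jerison, L. Levine and S. Sheffield, Logarithmic fluctuations for internal DLA, \emph{J. Amer. Math. Soc.} 25 (2012). arXiv:1010.2483.
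\bibitem{JLSc} D. Jerison, L. Levine and S. Sheffield, Internal DLA for cylinders, in \emph{Advances in Analysis: The Legacy of Elias M. Stein}, Princeton University Press, 2014.
\bibitem{K} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985), 105--150.
\bibitem{KM} J. Krug and P. Meakin, Kinetic roughening of Laplacian fronts, \emph{Phys. Rev. Lett.} 66 (1991), 703--706.
\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{LP} L. Levine and Y. Peres, Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile, \emph{Potential Anal.} 30 (2009), 1--27.
\bibitem{N} M. Nicoletti, Interface fluctuations in competitive erosion, slides, 2022. \texttt{math.mit.edu/\textasciitilde mnicolet/erosion\_talk.pdf}.
\end{thebibliography}

\end{document}
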